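\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bgam}{\overline{\gamma}}
\newcommand{\bV}{\overline{V}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
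\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Almost global existence for rotating compressible fluids]{Almost global existence for weakly compressible and fast rotating inviscid fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isentropic Euler equations with Coriolis force in $\R^3$, for ill-prepared data, when the Mach and Rossby numbers both equal $\eps$. For Schwartz data of any size and without any symmetry, we prove that the lifespan of the strong solution exceeds every power of $1/\eps$. For localized Gevrey data it is at least $\exp(\eps^{-\beta})$, $\beta>0$. The best bound known before was $\eps^{-\alpha}$, $\alpha<1$. Global existence is false: for a large class of compactly supported data the lifespan is at most $\exp(C/\eps)$. The proof shows that all the Picard iterates decay essentially like free waves. It combines a bound on the measure of the resonant sets with quantitative semialgebraic geometry.
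\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the lifespan of strong solutions of the system
\begin{equation}\tag{CRE$_\eps$}\label{CRE}
\left\{
\begin{aligned}
&\partial_t(\rho^\eps u^\eps)+\dive(\rho^\eps u^\eps\otimes u^\eps)+\frac1{\eps^2}\nabla P(\rho^\eps)+\frac1\eps\, e_3\wedge(\rho^\eps u^\eps)=0,\\
&\partial_t\rho^\eps+\dive(\rho^\eps u^\eps)=0,
\end{aligned}
\right.
\end{equation}
posed in the whole space $\R^3$. It governs the density $\rho^\eps$ and the velocity $u^\eps$ of an inviscid gas in a frame which rotates about the vertical vector $e_3$. The pressure is $P(\rho)=\rho^\gamma/\gamma$ with $\gamma>1$. The small parameter $\eps$ is both the Mach number and the Rossby number, so that sound waves and inertial waves oscillate on the same time scale and are coupled at leading order. The data are ill prepared: $u^\eps$ and $(\rho^\eps-1)/\eps$ are initially of size one, and satisfy no balance condition.

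As $\eps\to0$, the waves disperse more and more quickly, and the formation of singularities is delayed. We want to know how long this delay is for a smooth localized disturbance.

\subsection{Rotating compressible fluids and related systems}

If one divides the time by $\eps$ and multiplies the velocity by $\eps$, then \eqref{CRE} becomes the same system with $\eps=1$, for data at distance $O(\eps)$ from rest. We therefore face a small data problem for a quasilinear system with quadratic nonlinearity. It lies between two classical systems.

The first is the compressible Euler system without rotation. For irrotational flows it reduces to a wave equation, and small localized solutions live for a time $\exp(c/\eps)$ \cite{JK,Si91}. In general they then blow up \cite{Si85,JZ,LS}. The second is the incompressible Euler--Coriolis system
\begin{equation}\tag{EC}\label{EC}
\partial_tu+u\cdot\nabla u+e_3\wedge u+\nabla p=0,\qquad \dive u=0 .
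\end{equation}
For small localized axisymmetric data, Y.~Guo, C.~Huang, B.~Pausader and K.~Widmayer \cite{GHPW} obtained a lifespan longer than any power of $1/\eps$. Global existence was then proved in \cite{GPW}, and X.~Ren and G.~Tian \cite{RT} removed the symmetry assumption.

Both theories use a scaling vector field. The system \eqref{CRE} has none, since the sound speed and the speed of rotation define a length. The flow cannot be assumed irrotational either. Moreover, the two dispersion relations have degenerate Hessians along the vertical axis, one of them also along the horizontal plane, and they cross at two conical points.

\subsection{Known results}

The use of dispersion for fast rotating incompressible fluids is described in the book \cite{CDGG}. For viscous compressible fluids in a slab, the limit $\eps\to0$ of weak solutions was studied by E.~Feireisl, I.~Gallagher and A.~Novotn\'y \cite{FGN}.

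The study of \eqref{CRE} in $\R^3$ was started by V.-S.~Ngo and S.~Scrobogna \cite{NS}. Using Strichartz estimates away from the degenerate frequencies, they proved that the lifespan is at least of order $\eps^{-\alpha}$ for some small $\alpha>0$. P.~Mu \cite{Mu} treated all frequencies and reached $\alpha=1/7$. M.~Fujii, Y.~Li and P.~Mu \cite{FLM} identified the limit for data with a two-dimensional part. To our knowledge, the best lower bound is due to H.~Ko, B.~Pausader, R.~Takada and K.~Widmayer \cite{KPTW}, who obtained every $\alpha<1$ for data in $H^s$, $s>7/2$, with no localization. They also showed that the decay rate $t^{-1}$ of free waves is optimal, and they asked whether small data give global solutions, as they do for \eqref{EC}. We know of no better lower bound for localized data, however smooth or symmetric.

\subsection{Main result and structure of the paper}

Set $\bgam=(\gamma-1)/2$ and $(\rho^\eps)^{\bgam}=1+\eps\bgam b^\eps$. As in \cite{NS}, the unknown $U^\eps=(u^\eps,b^\eps)$ solves a symmetric hyperbolic system,
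\begin{equation}\label{eq:sym}
\partial_tU^\eps-\frac1\eps\B U^\eps+\A(U^\eps,D)U^\eps=0,\qquad U^\eps|_{t=0}=U_0=(u_0,b_0),
\end{equation}
where, for $U=(u,b)$ and $U'=(u',b')$,
\[
\B U=-\begin{pmatrix}e_3\wedge u+\nabla b\\ \dive u\end{pmatrix},\qquad
\A(U,D)U'=\begin{pmatrix}u\cdot\nabla u'+\bgam\, b\nabla b'\\ u\cdot\nabla b'+\bgam\, b\dive u'\end{pmatrix}.
\]
The operator $\B$ is skew-adjoint on every $H^s(\R^3)$. For $U_0\in H^3$, there is a unique maximal solution $U^\eps\in C([0,T^\star_\eps);H^3)$, and its $H^3$ norm is unbounded if $T^\star_\eps<\infty$ (see \cite{Ma}). We take data in the space $Y$ with norm
\[
\norm{U_0}_Y=\norm{U_0}_{H^3}+\norm{(1+|x|)U_0}_{L^1}.
\]
Our main result says that, up to an exponentially long time, only the very high frequencies of the data can limit the lifespan.

\begin{theorem}\label{th:main}
There are positive constants $\kappa$, $c$, $C$, $\eps^\star$, depending only on $\gamma$, with the following property. Let $0<\eps\leq\eps^\star$ and $\norm{U_0}_Y\leq1$, and set $\delta_\eps=\norm{\one_{\{|D|\geq\eps^{-\kappa}\}}U_0}_{H^3}$. Then
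\begin{equation}\label{eq:main}
T^\star_\eps>T_\eps:=\min\Big\{\exp(\eps^{-\kappa}),\ \frac{c}{\delta_\eps}\Big\}.
\end{equation}
Moreover, for $0\leq t\leq T_\eps$,
\begin{equation}\label{eq:asymp}
\norm{U^\eps(t)-e^{t\B/\eps}U_0}_{H^3}\leq\eps^{1/2}+C\delta_\eps,\qquad
\norm{U^\eps(t)}_{W^{1,\infty}}\leq\frac{\eps^{3/4}}{\eps+t}+C\delta_\eps .
\end{equation}
\end{theorem}

The condition $\norm{U_0}_Y\leq1$ is only a normalization, because $M^{-1}U^\eps(t/M)$ solves \eqref{eq:sym} with $M\eps$ in place of $\eps$. Estimating $\delta_\eps$ gives at once the following statement.

\begin{cor}\label{cor}
Fix $U_0\in Y$, of any size. For $\eps$ small enough, and with $c>0$ independent of $\eps$, the following bounds hold.
\begin{enumerate}
\item If $U_0\in H^s$ with $s>3$, then $T^\star_\eps\geq c\,\eps^{-\kappa(s-3)}$. In particular, for Schwartz data, $\eps^kT^\star_\eps\to\infty$ for every $k$.
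\item If $e^{|D|^a}U_0\in L^2$ for some $a\in(0,1]$, then $T^\star_\eps\geq\exp(c\,\eps^{-\kappa a})$.
\end{enumerate}
\end{cor}

The second case includes Gaussians and compactly supported Gevrey functions. It cannot be improved to global existence.

\begin{prop}\label{pr:blow}
Let $U_0\in H^3$ have compact support, and suppose that
\begin{equation}\label{eq:pos}
\int_{\R^3}e^{\lambda x_3}\,(b_0+u_0\cdot e_3)\,dx>0\qquad\text{for some }\lambda>0 .
\end{equation}
Then $T^\star_\eps\leq\exp(C/\eps)$ for $\eps$ small enough, with $C$ independent of $\eps$.
\end{prop}

\begin{rem}\mbox{}
\begin{enumerate}
\item For compactly supported Gevrey data satisfying \eqref{eq:pos}, we obtain
\[
\exp(\eps^{-\beta})\leq T^\star_\eps\leq\exp(C\eps^{-1})\qquad\text{for some }\beta>0.
\]
Thus the question of \cite{KPTW} has a negative answer, and almost global existence holds instead. Condition \eqref{eq:pos} holds for $U_0$ or for $-U_0$, unless $b_0+u_0\cdot e_3$ has zero integral on every horizontal plane.
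\item Proposition \ref{pr:blow} is a short adaptation of the test function method of T.~Sideris \cite{Si85}, in the form used in \cite{JZ,LS}. The substance of the paper is the lower bound.
\item Our exponent $\kappa$ is small and we do not compute it. We do not know whether $T^\star_\eps\geq\exp(c/\eps)$, nor whether finitely many derivatives suffice for a bound beyond all powers.
\end{enumerate}
\end{rem}

Let us describe the strategy. In \cite{NS}, the solution is the sum of a free wave and of a small remainder, which is controlled by energy estimates. We keep this scheme, but replace the free wave by a Picard expansion of order about $\eps^{-\kappa}$. We then have to show that its $n$-th term decays like $t^{-1}$, with a constant which is only exponential in $n$.

We work with the Fourier transform in space and time. Let $W(\tau,\xi)$ be the regularized inverse of the distance from $\tau$ to the spectrum of $-i\widehat\B(\xi)$. We prove that, up to acceptable losses, $W*W(\zeta)\lesssim1/|\zeta|$, and that $W$ has bounded integrals on all hyperplanes. The first fact shows that the Fourier transform of every iterate is dominated by $W$. By the second fact, its Radon transform is bounded. Boundedness alone gives no decay. However, the iterates are built from semialgebraic functions, so their Radon transforms cannot oscillate much, and a bounded function with few oscillations has a Fourier transform of size $t^{-1}$. No vector field or normal form is needed, and the degenerate frequencies require no separate treatment.

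Several ideas come from elsewhere. Weights such as $W$ are familiar from the spaces of J.~Bourgain \cite{Bo}, and pointwise Fourier majorants which are stable under convolution were used for the Navier--Stokes equations in \cite{LJS}. The principle that a semialgebraic oscillatory integral is controlled by the measure of sublevel sets is the stationary set method of S.~Basu, S.~Guo, R.~Zhang and P.~Zorin-Kranich \cite{BGZZ}. It does not give the dependence on $n$ that we need. We obtain that dependence from a piecewise polynomial approximation, in the spirit of the Yomdin--Gromov parametrizations and of their analytic versions \cite{Yo,BN}.

Section \ref{se:prel} collects the semialgebraic tools. In Section \ref{se:data} we pass to conservative variables and truncate the data. Section \ref{se:lin} contains the estimates on $W$. In Section \ref{se:nl} we construct the approximate solution, and we prove Theorem \ref{th:main} and Proposition \ref{pr:blow}. The approximation result is proved in the appendix.

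\section{Preliminaries}\label{se:prel}

Unless otherwise stated, $C$ and $c$ are positive constants which depend at most on $\gamma$ and may vary between occurrences. They never depend on $\kappa$. The letter $N$ denotes a large integer, and factors $N^C$ will be harmless. We set
\begin{equation}\label{eq:nu}
\nu=e^{-N},\qquad\alpha=\frac12-\frac1N .
\end{equation}

\subsection{Semialgebraic sets}

\begin{defn}
Let $d\geq2$. A subset of $\R^m$ has \emph{complexity at most $d$} if it is defined by a Boolean combination of sign conditions on at most $d$ real polynomials of degree at most $d$. A real or complex function has complexity at most $d$ if its graph has.
\end{defn}

No condition is imposed on the coefficients. In a fixed dimension, cylindrical algebraic decomposition has polynomial size. We use this classical fact in the following form; see \cite{Co} and \cite[Chapters 11 and 14]{BPR}.

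\begin{prop}\label{pr:CAD}
For each $m$ there is $C=C(m)$ such that the following hold.
\begin{enumerate}
\item A set defined by a first order formula with at most $m$ real variables in all, involving at most $d$ polynomials of degree at most $d$, has complexity at most $d^C$.
\item Let $E\subset\R^{m-1}\times\R$ have complexity at most $d$ and finite vertical fibres. Then $\R^{m-1}$ splits into at most $d^C$ sets, over each of which $E$ is the union of the graphs of at most $d^C$ functions $y_1<y_2<\cdots$. These sets and functions have complexity at most $d^C$.
\end{enumerate}
\end{prop}

By (1), a bounded number of sums, products, quotients, minima and compositions increases the complexity at most polynomially. Integration does not preserve semialgebraic functions, but it does so approximately.

\begin{prop}\label{pr:int}
There is an absolute constant $C_0$ with the following property. Let $m\geq1$, $m'\geq0$, $m+m'\leq8$, $\ell\geq2$ and $2\leq d\leq e^\ell$. Let $h:\R^m\times\R^{m'}\to\mathbb C$ have complexity at most $d$, be bounded by $e^\ell$, and vanish outside $[-e^\ell,e^\ell]^{m+m'}$. Suppose that $\int|h(x,y)|\,dy\leq M$ for all $x$. Then
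\[
\int h(\cdot,y)\,dy=\sum_jc_j\one_{E_j}+r,\qquad\sum_j|c_j|\leq(d\ell)^{C_0}M,\qquad\norm r_{L^1}+\norm r_{L^2}\leq e^{-\ell},
\]
where the sum is finite and the $E_j$ are bounded sets of complexity at most $\ell^{C_0}$. When $m'=0$ there is no integration.
\end{prop}

The proof is in the appendix. Note that the complexity of the $E_j$ does not depend on $d$. This is what allows us to apply the proposition repeatedly.

\subsection{Auxiliary estimates}

By \eqref{eq:nu},
\begin{equation}\label{eq:alpha}
y^{-1}\leq e^6y^{-2\alpha}\quad\text{for }y\geq\nu^3,\qquad\qquad y\leq e^2y^{2\alpha}\quad\text{for }0\leq y\leq\nu^{-1}.
\end{equation}
This lets us replace the exponent $1/2$, which may produce logarithmic divergences, by $\alpha$.

\begin{lemma}\label{le:poly}
Let $I\subset[-N^2,N^2]$ be an interval and $Q\neq0$ a polynomial of degree at most $3$. Then
\begin{equation}\label{eq:cubic}
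\int_I\Big(\frac{|Q|+|Q'|+|Q''|}{|Q|}\Big)^{\alpha}dx\leq N^C .
\end{equation}
If $Q$ has degree at most $2$ and has a coefficient of modulus at least $a>0$, then
\begin{equation}\label{eq:quad}
\int_I|Q|^{-\alpha}dx\leq N^Ca^{-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Let $x_i$ be the complex roots of $Q$. The quotient in \eqref{eq:cubic} is at most $(1+\sum_i|x-x_i|^{-1})^2$, and $\int_I|x-x_i|^{-2\alpha}dx\leq|I|+N$. This gives \eqref{eq:cubic}. In the quadratic case, $|Q|+|Q'|+|Q''|\geq N^{-C}a$ on $I$, and \eqref{eq:quad} follows.
\end{proof}

\section{Decomposition of the initial data}\label{se:data}

From now on we use the fast time. The function $V(t,x)=\eps U^\eps(\eps t,x)$ solves
\begin{equation}\label{eq:V}
\mathcal E(V):=\partial_tV-\B V+\A(V,D)V=0,\qquad V|_{t=0}=\eps U_0 .
\end{equation}
We shall also need a nonlinearity in divergence form. For $V=(u,b)$, let
\[
\Theta(V)=(w,\rho-1),\qquad\rho=(1+\bgam b)^{1/\bgam},\qquad w=\rho u .
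\]
The map $\Theta$ is an analytic diffeomorphism near $0$, and $\Theta(V)=V+O(|V|^2)$. For $Z=(w,\rho-1)$, set
\[
\F_j(Z)=-\Big(\frac{w_jw}{\rho}+\Pi(\rho)e_j,\ 0\Big),\qquad\Pi(\rho)=P(\rho)-P(1)-(\rho-1),
\]
and $\dive\F=\sum_j\partial_j\F_j$. The $\F_j$ are analytic near $0$ and vanish there to second order. A direct calculation shows that, for any $C^1$ function $V$ with $1+\bgam b>0$, and $Z=\Theta(V)$,
\begin{equation}\label{eq:cons}
\partial_tZ-\B Z-\dive\F(Z)=\Theta'(V)\,\mathcal E(V).
\end{equation}

Let $\kappa>0$ be a small number, to be chosen in Section \ref{se:nl}, and let
\begin{equation}\label{eq:param}
R=\lceil\eps^{-\kappa}\rceil,\qquad N=2R^3,\qquad T_0=\eps^{-1}e^R .
\end{equation}
We always take $\eps$ small in terms of $\kappa$ and $\gamma$. In particular $\log(1/\eps)\leq R$ and $T_0\leq e^{2R}\leq\nu^{-1}$. Fix a smooth radial function $0\leq\psi\leq1$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$, and put $\overline U_0=\psi(D/R)U_0$.

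\begin{lemma}\label{le:data}
Let $\norm{U_0}_Y\leq1$. Then $\norm{U_0-\overline U_0}_{H^3}\leq\delta_\eps$, and there is a real function $Z_0$, with Fourier transform supported in $\{|\xi|\leq2R^2\}$, such that
\[
\norm{Z_0}_Y\leq C,\qquad\norm{\eps Z_0-\Theta(\eps\overline U_0)}_{H^3}\leq(C\eps)^{R+1}.
\]
\end{lemma}

\begin{proof}
The first bound is clear. The space $Y$ is an algebra, because $H^3$ is one and embeds in $L^\infty$. The operators $\psi(D/R)$ are uniformly bounded on $Y$. Let $\eps Z_0$ be the Taylor polynomial of degree $R$ of $\Theta$, evaluated at $\eps\overline U_0$. In the Taylor series, the term of degree $n$ has norm at most $(C\eps)^n$ in $Y$ and frequencies in $\{|\xi|\leq2nR\}$. The lemma follows.
\end{proof}

\section{Resonance estimates for the linear system}\label{se:lin}

The symbol $\widehat\B(\xi)$ is skew-Hermitian, with characteristic polynomial $\lambda^4+(1+|\xi|^2)\lambda^2+\xi_3^2$. As computed in \cite{NS}, its eigenvalues are the numbers $i\omega$, where $\omega$ belongs to
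\[
\Lambda(\xi)=\Big\{\tfrac12\big(\pm|\xi+e_3|\pm|\xi-e_3|\big)\Big\}.
\]
Each of the four choices of signs defines a $1$-Lipschitz function $\omega(\xi)$, which we call a \emph{branch}. For $\zeta=(\tau,\xi)\in\R^4$, we define
\[
W(\zeta)=\frac{\one_{\D}(\zeta)}{\nu+\dist(\tau,\Lambda(\xi))},\qquad\D=\big\{|\tau|\leq e^{5N^2},\ |\xi|\leq N\big\}.
\]
The complexity of $W$ is bounded by an absolute constant. One branch satisfies $|\omega(\xi)|\leq|\xi|$, so for $\zeta\in\D$ and $n\geq1$ we have
\begin{equation}\label{eq:Wbasic}
1\leq C(\nu+|\zeta|)W(\zeta),\qquad\big|(i\tau+n\nu-\widehat\B(\xi))^{-1}\big|\leq CW(\zeta),\qquad\int_\R W(\tau',\xi)\,d\tau'\leq CN^2 .
\end{equation}
This section is devoted to the following theorem.

\begin{theorem}\label{th:W}
For $N$ large, for every affine hyperplane $\mathcal H\subset\R^4$ and every $\zeta\in\R^4$,
\begin{equation}\label{eq:W}
\int_{\mathcal H}W\leq N^C,\qquad\qquad(W*W)(\zeta)\leq\frac{N^C}{\nu+|\zeta|}.
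\end{equation}
\end{theorem}

Both inequalities come from bounds on the measure of sublevel sets. We prove these in prolate spheroidal coordinates.

\begin{lemma}\label{le:one}
For every branch $\omega$, every unit vector $\theta\in\R^4$ and every $\beta\in\R$,
\[
\meas\big\{|\xi|\leq2N:\ |\theta\cdot(\omega(\xi),\xi)-\beta|\leq\nu\big\}\leq N^C\nu .
\]
\end{lemma}

\begin{proof}
After a horizontal rotation, $\theta=(\theta_0,\theta_1,0,\theta_3)$. We change $\theta_1$ by at most $\nu^2$ so that $|\theta_1|\geq\nu^2$, at the cost of replacing the tolerance $\nu$ by $2\nu$. We may discard the set $\{|\xi_2|\leq\nu\}$, which has measure $O(N^2\nu)$.

Define $\sigma$ by $\omega+\sigma=\pm|\xi+e_3|$ and $\omega-\sigma=\pm|\xi-e_3|$, with the signs of the branch. Then
\[
\omega\sigma=\xi_3,\qquad\omega^2+\sigma^2=1+|\xi|^2,\qquad\xi_1^2+\xi_2^2=(\omega^2-1)(1-\sigma^2).
\]
Let $s=\theta_0\omega+\theta_1\xi_1+\theta_3\omega\sigma$. On each half-space $\{\pm\xi_2>0\}$, the triple $(s,\omega,\sigma)$ is a system of coordinates, and
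\[
d\xi=\frac{|\omega^2-\sigma^2|}{|\theta_1\xi_2|}\,ds\,d\omega\,d\sigma,\qquad(\theta_1\xi_2)^2=Q_s(\omega,\sigma):=\theta_1^2(\omega^2-1)(1-\sigma^2)-(s-\theta_0\omega-\theta_3\omega\sigma)^2 .
\]
Since $|\theta_1\xi_2|\geq\nu^3$, we see from \eqref{eq:alpha} that the measure is at most
\[
N^C\int_{|s-\beta|\leq2\nu}\iint_{|\omega|,|\sigma|\leq CN}|Q_s|^{-\alpha}\,d\omega\,d\sigma\,ds .
\]
The polynomial $Q_s$ is quadratic in $\omega$, with leading coefficient
\[
-(\theta_1^2+\theta_3^2)\sigma^2-2\theta_0\theta_3\sigma+\theta_1^2-\theta_0^2 .
\]
One of the numbers $\theta_1^2+\theta_3^2$ and $|\theta_1^2-\theta_0^2|$ is at least $1/4$. We conclude by applying \eqref{eq:quad} in $\omega$ and then in $\sigma$.
\end{proof}

The interaction of two waves will lead to a cubic polynomial. The next lemma controls how close it can be to having a triple root.

\begin{lemma}\label{le:cubic}
Let $r>0$ and $k,s,m$ be real numbers, all of modulus at most $CN$. Set $S=r^2+k^2+4$, $z=(r^2+k^2+s^2)^{1/2}$ and
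\begin{equation}\label{eq:B}
B(m)=r^2(s^2+m^2-S)+(2k-sm)\big(km^2-\tfrac12Ssm+ks^2\big).
\end{equation}
Then $\Gamma=|B'(m)|+|B''(m)|$ satisfies
\[
\Gamma\leq N^Cz^2,\qquad\qquad|s^2-m^2|\leq N^C\,\Gamma^{1/2}/z .
\]
\end{lemma}

\begin{proof}
The coefficients of $m^3$, $m^2$ and $m$ in $B$ are
\[
b_3=-ks,\qquad b_2=r^2+2k^2+\tfrac12Ss^2,\qquad b_1=-ks(S+s^2).
\]
They are bounded by $N^Cz^2$, which gives the first inequality. The quantity
\[
J=\tfrac14B''(m)^2-3b_3B'(m)=b_2^2-3b_1b_3
\]
is therefore at most $N^Cz^2\Gamma$. On the other hand, expanding gives
\begin{equation}\label{eq:sos}
J=r^2(r^2+4k^2+Ss^2)+\tfrac1{16}(8k^2-Ss^2)^2+\tfrac3{16}s^4(S^2-16k^2).
\end{equation}
The three terms are nonnegative, because $S^2-16k^2\geq(4-k^2)^2$.

If $|k|\leq1$, then $S^2-16k^2\geq9$. So \eqref{eq:sos} bounds $r^2$ and $s^2$, and then $k^2$, by $N^CJ^{1/2}$. Hence $z^4\leq N^Cz^2\Gamma$, and the second inequality follows.

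If $|k|\geq1$, then $1\leq z\leq CN$. Write $a\approx b$ when $|a-b|\leq N^C\Gamma^{1/2}$, and note that $\Gamma\approx0$. By \eqref{eq:sos},
\[
r^2\approx0,\qquad Ss^2\approx8k^2,\qquad S^2s^4\approx16k^2s^4 .
\]
The last two relations give $s^4\approx4k^2$. Since $B''(m)=-6ksm+2r^2+4k^2+Ss^2\approx0$, the first two give $sm\approx2k$. Thus $s^2(m^2-s^2)\approx0$. Multiplying by $S$, we get $8k^2(m^2-s^2)\approx0$, which proves the lemma.
\end{proof}

\begin{lemma}\label{le:two}
Let $\omega_1,\omega_2$ be two branches, $|\xi|\leq2N$, $\tau\in\R$, and $\Phi(\eta)=\omega_1(\frac\xi2+\eta)+\omega_2(\frac\xi2-\eta)$. Then
\[
\meas\big\{|\eta|\leq N:\ |\Phi(\eta)-\tau|\leq\nu\big\}\leq\frac{N^C\nu}{\nu+|\tau|+|\xi|}.
\]
\end{lemma}

\begin{proof}
The set is empty unless $|\tau|\leq CN$. Let $r=(\xi_1^2+\xi_2^2)^{1/2}$ and $k=\xi_3$. We move $\xi$ by at most $\nu$ so that $r\geq\nu$, and we replace the tolerance $\nu$ by $2\nu$.

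\medskip\noindent\textit{Step 1. Change of variables.} Let $p=\frac\xi2+e_3$ and $q=\frac\xi2-e_3$, so that $|p\wedge q|=r$. The function $2\Phi$ is a signed sum of the distances from $\eta$ to the vertices $\pm p$, $\pm q$ of a parallelogram. We group the vertices by diagonals. With the signs which occur in $\Phi$, define $F,f,G,g$ by
\[
F+f=\pm|\eta+p|,\quad F-f=\pm|\eta-p|,\quad G+g=\pm|\eta+q|,\quad G-g=\pm|\eta-q| .
\]
Then $\Phi=F+G$ and
\begin{equation}\label{eq:FG}
p\cdot\eta=Ff,\qquad q\cdot\eta=Gg,\qquad|\eta|^2=F^2+f^2-|p|^2=G^2+g^2-|q|^2 .
\end{equation}
Put $s=F+G$, $m=F-G$, $\lambda=f+g$ and $\mu=f-g$. These numbers are $O(N)$, and \eqref{eq:FG} gives
\begin{equation}\label{eq:constraint}
sm+\lambda\mu=2k,\qquad\qquad s\mu+m\lambda=4\eta_3 .
\end{equation}
Let $\Delta=\det(p,q,\eta)$. We discard the points within distance $\nu$ of the plane $\{\Delta=0\}$ or of the plane $\{\eta_3=0\}$. Their measure is $O(N^2\nu)$, which is acceptable. On the remaining set, $|\Delta|\geq\nu^2$ and $\max\{|\lambda|,|\mu|\}\geq\nu^2$.

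Where $\lambda\neq0$, the triple $(s,m,\lambda)$ determines $\mu$. By \eqref{eq:FG}, it then determines $\eta$ up to reflection in $\{\Delta=0\}$. We have
\begin{equation}\label{eq:jac}
d\eta=\frac{|F^2-f^2|\,|G^2-g^2|}{2|\Delta|}\,ds\,dm\,\frac{d\lambda}{|\lambda|}.
\end{equation}
Indeed, the map $\eta\mapsto(p\cdot\eta,q\cdot\eta,|\eta|^2)$ has Jacobian $2|\Delta|$. The map $(s,m,\lambda,\mu)\mapsto(Ff,Gg,F^2+f^2,G^2+g^2)$ has Jacobian $|F^2-f^2||G^2-g^2|$. The difference of its last two components is $sm+\lambda\mu$, and fixing this difference divides the Jacobian by $|\partial_\mu(sm+\lambda\mu)|=|\lambda|$. The same formula holds with $\mu$ in place of $\lambda$.

\medskip\noindent\textit{Step 2. The determinant.} We have $\Delta^2=r^2|\eta|^2-|Ffq-Ggp|^2$. With $S=|\xi|^2+4$,
\[
4|\eta|^2=s^2+m^2+\lambda^2+\mu^2-S,\qquad2(Ffq-Ggp)=\lambda\big(\tfrac m2\xi-se_3\big)+\mu\big(\tfrac s2\xi-me_3\big).
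\]
Expanding, and using $\lambda\mu=2k-sm$, we find
\begin{equation}\label{eq:Delta}
4\Delta^2=A_1(m)\lambda^2+B(m)+A_2(m)\mu^2,
\end{equation}
where $B$ is the polynomial \eqref{eq:B} and
\[
A_1(m)=-\tfrac14|\xi|^2m^2+ksm+r^2-s^2,\qquad A_2(m)=-m^2+ksm+r^2-\tfrac14s^2|\xi|^2 .
\]
Let $z^2=|\xi|^2+s^2$. Each of $A_1$ and $A_2$ has a coefficient of modulus at least $N^{-C}z^2$. For $A_1$, this follows from $z^2\leq2|\xi|^2+|r^2-s^2|$. Also $B$ is not the zero polynomial, since $b_2\geq r^2$. As $4FG=s^2-m^2$, Lemma \ref{le:cubic} and \eqref{eq:alpha} give $|FG|\leq N^C(\Gamma/z^2)^\alpha$. Lemma \ref{le:poly} now shows that, for each fixed $s$,
\begin{equation}\label{eq:mint}
\int_{|m|\leq CN}\big(|A_1|^{-\alpha}+|A_2|^{-\alpha}+|FG|\,|B|^{-\alpha}\big)\,dm\leq N^Cz^{-2\alpha}\leq\frac{N^C}{z}.
\end{equation}

\medskip\noindent\textit{Step 3. Integration.} Consider the region $|\mu|\leq|\lambda|$. It is covered by $O(N)$ dyadic pieces $L\leq\lambda^2\leq2L$, with $\nu^4\leq L\leq CN^2$. On such a piece, the numerator in \eqref{eq:jac} is at most $N^C(L^{1/2}+|FG|)$. Writing $\lambda^2=Lv$ with $1\leq v\leq2$, we get from \eqref{eq:Delta}
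\[
4v\Delta^2=A_1Lv^2+Bv+A_2(2k-sm)^2/L .
\]
Fix $s$ and $m$. By \eqref{eq:alpha}, and by \eqref{eq:quad} in the variable $v$, the integral of the density \eqref{eq:jac} with respect to $\lambda$ over the piece is at most
\[
N^C\big(L^{1/2}+|FG|\big)\max\{L|A_1|,|B|\}^{-\alpha}\leq N^C\big(|A_1|^{-\alpha}+|FG|\,|B|^{-\alpha}\big).
\]
In the region $|\lambda|\leq|\mu|$ we integrate with respect to $\mu$, and we get the same bound with $A_2$. We sum over the pieces, use \eqref{eq:mint}, and integrate over $|s-\tau|\leq2\nu$. On this interval $z\geq c(\nu+|\tau|+|\xi|)$, because $r\geq\nu$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:W}]
Let $\mathcal H=\{\theta\cdot\zeta=\beta\}$ with $|\theta|=1$. The function $\nu+\dist(\tau,\Lambda(\xi))$ changes by a bounded factor when $\zeta$ moves by at most $\nu$. We may therefore compare the integral on $\mathcal H$ with an average on the slab $|\theta\cdot\zeta-\beta|\leq\nu$. Writing $\tau=\omega(\xi)+a$ and using Lemma \ref{le:one}, we get
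\[
\int_{\mathcal H}W\leq\frac C\nu\sum_\omega\int_{|a|\leq2e^{5N^2}}\frac{\meas\{|\xi|\leq2N:|\theta\cdot(\omega(\xi)+a,\xi)-\beta|\leq\nu\}}{\nu+|a|}\,da\leq N^C .
\]

For the convolution, we may assume $|\xi|\leq2N$. We shall use twice the identity $\frac1{XY}=\frac1{X+Y}(\frac1X+\frac1Y)$. Integrating first in the time frequency, we obtain
\[
(W*W)(\tau,\xi)\leq CN^2\sum_{\omega_1,\omega_2}\int_{|\eta|\leq N}\frac{d\eta}{\nu+|\tau-\Phi(\eta)|}.
\]
By Lemma \ref{le:two}, each of these integrals is at most
\[
\frac C\nu\int_{|s|\leq CN}\frac{\meas\{|\eta|\leq N:|\Phi-s|\leq\nu\}}{\nu+|\tau-s|}\,ds
\leq\int_{|s|\leq CN}\frac{N^C\,ds}{(\nu+|\tau-s|)(\nu+|s|+|\xi|)}\leq\frac{N^C}{\nu+|\zeta|}.\qedhere
\]
\end{proof}

\section{The nonlinear part}\label{se:nl}

We look for the solution of \eqref{eq:V} in the form $V=\bV+\tV$, where $\bV$ is given by the next theorem. The parameters are those of \eqref{eq:nu} and \eqref{eq:param}.

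\begin{theorem}\label{th:app}
Let $\kappa$ be small in terms of $\gamma$, let $\eps$ be small in terms of $\kappa$ and $\gamma$, and let $\norm{U_0}_Y\leq1$. There is a real function $\bV\in C^1([0,T_0];H^4)$ such that, for $0\leq t\leq T_0$,
\begin{gather}
\norm{\bV(t)}_{H^4}+(1+t)\norm{\bV(t)}_{W^{4,\infty}}\leq\eps N^C,\label{eq:app1}\\
\norm{\mathcal E(\bV)(t)}_{H^3}+\norm{\bV(0)-\eps\overline U_0}_{H^3}\leq\eps^{R/2}.\label{eq:app2}
\end{gather}
\end{theorem}

We first introduce spaces in which the Picard iterates can be multiplied. We then prove Theorem \ref{th:app}, and finally we estimate the lifespan from below and from above.

\subsection{Dispersive and bilinear estimates}

In this part, $\widehat f$ denotes the Fourier transform in $(t,x)$. For $0\leq n\leq R$, let
\[
\nu_n=\nu^{2N-n},\qquad\D_n=\big\{|\tau|\leq n\nu_0^{-2},\ |\xi|\leq2nR^2\big\}\subset\D .
\]
Note that $\D_{n_1}+\D_{n_2}=\D_{n_1+n_2}$. We write $\norm g_*=\norm g_{L^2_\xi L^1_\tau}$. For functions supported in $\{|\xi|\leq N\}$,
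\begin{equation}\label{eq:star}
\norm g_{L^1}\leq CN^{3/2}\norm g_*,\qquad\norm{g_1*g_2}_*\leq CN^{3/2}\norm{g_1}_*\norm{g_2}_* .
\end{equation}
Proposition \ref{pr:int} will always be applied with $\ell=N^3$. Accordingly, we call a set \emph{simple} if it has complexity at most $N^{3C_0}$.

\begin{defn}
For $1\leq n\leq R$, the space $X_n$ consists of the functions $f$ such that $\widehat f$ is supported in $\{|\xi|\leq2nR^2\}$ and $\norm{\widehat f}_*<\infty$. Its norm is
\[
\norm f_{X_n}=\inf\Big\{\sum_j|c_j|+\nu_n^{-1}\norm r_*\ :\ \widehat f=W\one_{\D_n}\sum_jc_j\one_{E_j}+r\Big\},
\]
where the sums are finite and the $E_j\subset\R^4$ are simple. For vectors, we add the norms of the components.
\end{defn}

\begin{lemma}\label{le:decay}
If $\norm f_{X_n}<1$, then $\norm{f(t)}_{H^4}\leq N^C$ for all $t\in\R$, and
\[
\norm{f(t)}_{W^{4,\infty}}\leq\frac{N^C}{1+t}\qquad\text{for }0\leq t\leq\nu^{-1}.
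\]
\end{lemma}

\begin{proof}
By \eqref{eq:Wbasic}, $\norm{\widehat f}_*\leq N^C$. With Bernstein's inequality, this gives the first bound, and the second one for $t\leq1$. For $1\leq t\leq\nu^{-1}$ it suffices, again by Bernstein's inequality, to bound $|f(t,x)|$. By \eqref{eq:star}, the remainder $r$ contributes at most $N^C\nu_n\leq N^C/t$.

Now let $E$ be a simple set. Write $(t,x)=L\theta$ with $|\theta|=1$, so that $L\geq t$. Then
\[
\int_{\D_n\cap E}e^{i(t\tau+x\cdot\xi)}W\,d\zeta=\int_\R e^{iL\beta}\varphi(\beta)\,d\beta,\qquad\varphi(\beta)=\int_{\{\theta\cdot\zeta=\beta\}}W\one_{\D_n\cap E}.
\]
By Theorem \ref{th:W}, $0\leq\varphi\leq N^C$. We apply Proposition \ref{pr:int} with $(m,m')=(1,3)$, in orthonormal coordinates adapted to $\theta$. A bounded simple subset of $\R$ is a union of at most $N^C$ intervals, so the Fourier transform of its indicator is at most $N^C/L$ at the point $L$. The integral is therefore bounded by $N^C/L+e^{-N^3}\leq N^C/t$.
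\end{proof}

Let $\G_n$ be the damped Duhamel operator
\[
\G_nf(t)=\int_{-\infty}^te^{(t-t')(\B-n\nu)}f(t')\,dt'.
\]
It is the Fourier multiplier with symbol $\widehat\G_n(\zeta)=(i\tau+n\nu-\widehat\B(\xi))^{-1}$.

\begin{lemma}\label{le:bil}
Let $n=n_1+n_2\leq R$, and let $\mathcal M$ be the identity or an entry of the matrix operator $\G_n\partial_j$. For scalar functions $f_1$, $f_2$,
\[
\norm{\mathcal M(f_1f_2)}_{X_n}\leq N^C\norm{f_1}_{X_{n_1}}\norm{f_2}_{X_{n_2}} .
\]
\end{lemma}

\begin{proof}
The symbol $M$ of $\mathcal M$ is a rational function of bounded degree. We have $|M|\leq N/\nu$ for $|\xi|\leq N$. By \eqref{eq:Wbasic}, we also have
\begin{equation}\label{eq:M}
|M(\zeta)|\leq C(\nu+|\zeta|)W(\zeta)\qquad\text{on }\D .
\end{equation}
Assume $\norm{f_i}_{X_{n_i}}<1$ and write $\widehat f_i=g_i+r_i$ as in the definition. By \eqref{eq:star}, the terms which contain a remainder satisfy
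\[
\norm{M\,(r_1*\widehat f_2+g_1*r_2)}_*\leq N^C\nu^{-1}(\nu_{n_1}+\nu_{n_2})\leq N^C\nu_n,
\]
since $n_1,n_2\leq n-1$. They are admissible remainders in $X_n$.

By bilinearity, it remains to treat $g_i=W\one_{\D_{n_i}\cap E_i}$ with $E_i$ simple. Then
\[
M\,(g_1*g_2)=W\one_{\D_n}\int_{\R^4}h(\cdot,\zeta')\,d\zeta',\qquad h(\zeta,\zeta')=\one_{\D_n}(\zeta)\frac{M(\zeta)}{W(\zeta)}\,g_1(\zeta-\zeta')\,g_2(\zeta').
\]
The function $h$ has complexity at most $N^C$. Its size and its support are bounded by $e^{N^3}$. By \eqref{eq:M} and Theorem \ref{th:W},
\[
\int|h(\zeta,\zeta')|\,d\zeta'\leq C(\nu+|\zeta|)\,(W*W)(\zeta)\leq N^C .
\]
Proposition \ref{pr:int} gives $\int h\,d\zeta'=\sum c_j\one_{E'_j}+r$, with simple sets $E'_j$, $\sum|c_j|\leq N^C$ and $\norm r_{L^2}\leq e^{-N^3}$. Finally, the Cauchy--Schwarz inequality in $\tau$ gives $\norm{Wr}_*\leq C\nu^{-1/2}e^{-N^3}\leq\nu_n$.
\end{proof}

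\subsection{Construction of the approximate solution}

We prove Theorem \ref{th:app} in three steps.

\medskip\noindent\textit{\textbf{Step 1.} The free wave.} Fix a smooth function $\chi\geq0$, supported in $[-1,0]$, with integral $1$. With $Z_0$ from Lemma \ref{le:data}, set
\[
Z_1=\G_1\big(\nu_0^{-1}\chi(t/\nu_0)\,Z_0(x)\big).
\]
Then $Z_1=0$ for $t\leq-\nu_0$, and $(\partial_t+\nu-\B)Z_1=0$ for $t\geq0$. Since the frequencies of $Z_0$ are at most $N$,
\begin{equation}\label{eq:Z10}
\norm{Z_1(0)-Z_0}_{H^3}\leq CN\nu_0 .
\end{equation}

We claim that $\norm{Z_1}_{X_1}\leq N^C$. We have $\widehat Z_1=\widehat\G_1(\zeta)\,\widehat\chi(\nu_0\tau)\,\widehat Z_0(\xi)$. For $|\tau|>\nu_0^{-2}$, this is at most $C\nu_0^{-1}\tau^{-2}|\widehat Z_0(\xi)|$. This part is thus a remainder with $\norm{\cdot}_*\leq C\nu_0$. On $\D_1$, we use the identities
\[
\widehat\chi(\nu_0\tau)=\int_\R\widehat\chi\,'(s)\,\one_{\{\nu_0\tau>s\}}\,ds,\qquad
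\widehat Z_0(\xi)=\int_{\R^3}Z_0(x)\Big(e^{iN|x|}-i\int_{-N|x|}^{N|x|}e^{-is}\,\one_{\{x\cdot\xi>s\}}\,ds\Big)dx .
\]
They express $\widehat\chi(\nu_0\tau)\widehat Z_0(\xi)$ as an integral of indicators of intersections $E$ of at most two half-spaces. The total mass is at most $CN\norm{(1+|x|)Z_0}_{L^1}\leq CN$. Up to an arbitrarily small error in $L^2(\D_1)$, we may replace this integral by a finite sum with the same bound on the mass. For each $E$, the entries of $\one_{\D_1\cap E}\,\widehat\G_1/W$ are bounded, by \eqref{eq:Wbasic}, and have bounded complexity. Proposition \ref{pr:int} with $m'=0$ then proves the claim.

\medskip\noindent\textit{\textbf{Step 2.} The iterates.} We define $Z_2,\dots,Z_R$ and the functions $\mathcal S_n$, $n\geq2$, by the following relations between formal power series in $z$:
\begin{equation}\label{eq:rec}
\dive\F\Big(\sum_{n=1}^Rz^nZ_n\Big)=\sum_{n\geq2}z^n\mathcal S_n,\qquad\qquad Z_n=\G_n\mathcal S_n\quad(2\leq n\leq R).
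\end{equation}
This is a recursion, because $\mathcal S_n$ involves only the $Z_j$ with $j<n$. All the $Z_n$ are real and vanish for $t\leq-\nu_0$.

The Taylor coefficients of degree $k$ of $\F$ have absolute sum at most $C^k$. To a monomial of degree $k$ we apply Lemma \ref{le:bil} $k-1$ times, using $\G_n\partial_j$ the last time. Hence there is $K=N^C$ such that $a_n=\norm{Z_n}_{X_n}$ satisfies
\[
a_1\leq K,\qquad a_n\leq\sum_{k=2}^nK^{k-1}\sum_{n_1+\dots+n_k=n}a_{n_1}\cdots a_{n_k}.
\]
By induction, $a_n\leq K^{2n-1}s_n$, where $s_n$ solves the same recursion with equalities and $K=1$. The partial sums $\Sigma_n=\sum_{j\leq n}6^{-j}s_j$ satisfy $\Sigma_n\leq\frac16+\Sigma_{n-1}^2/(1-\Sigma_{n-1})$, so they never exceed $\frac14$. Therefore $a_n\leq(6K^2)^n$. Lemma \ref{le:decay} gives
\begin{equation}\label{eq:Zn}
\sup_{t\in\R}\norm{Z_n(t)}_{H^4}+\sup_{0\leq t\leq T_0}(1+t)\norm{Z_n(t)}_{W^{4,\infty}}\leq N^{Cn}\qquad(1\leq n\leq R).
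\end{equation}
The space $H^4$ is an algebra, and $n$ has $2^{n-1}$ ordered decompositions into positive integers. Hence
\begin{equation}\label{eq:Sn}
\sup_{t\in\R}\norm{\mathcal S_n(t)}_{H^3}\leq N^{Cn}\quad(n\geq2),\qquad\qquad\norm{Z_n(0)}_{H^3}\leq\nu_0N^{Cn}\quad(2\leq n\leq R).
\end{equation}
For the second bound we used that $\mathcal S_n$ vanishes for $t\leq-\nu_0$.

\medskip\noindent\textit{\textbf{Step 3.} Summation.} Only finitely many exponents $C$ occur in this step and in Subsection \ref{se:life}, and they depend only on $\gamma$. Since $N\leq16\eps^{-3\kappa}$, we can now fix $\kappa$ so small that, for each of them and for small $\eps$,
\begin{equation}\label{eq:kappa}
N^C\leq\eps^{-1/5}.
\end{equation}
For $0\leq t\leq T_0$ we have $e^{\nu t}\leq e$. We remove the damping by setting
\[
\overline Z(t)=\sum_{n=1}^R(\eps e^{\nu t})^nZ_n(t).
\]
By \eqref{eq:Zn} and \eqref{eq:kappa}, $\overline Z$ satisfies the bound \eqref{eq:app1}, and the series in \eqref{eq:rec} converges in $H^3$ at $z=\eps e^{\nu t}$. Since $(\partial_t-\B)(e^{n\nu t}Z_n)=e^{n\nu t}\mathcal S_n$ for $2\leq n\leq R$, we get from \eqref{eq:Sn}
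\[
\norm{\partial_t\overline Z-\B\overline Z-\dive\F(\overline Z)}_{H^3}=\Big\Vert\sum_{n>R}(\eps e^{\nu t})^n\mathcal S_n\Big\Vert_{H^3}\leq\sum_{n>R}(e\,\eps^{4/5})^n\leq\eps^{3R/4}.
\]
By Lemma \ref{le:data}, \eqref{eq:Z10} and \eqref{eq:Sn},
\[
\norm{\overline Z(0)-\Theta(\eps\overline U_0)}_{H^3}\leq(C\eps)^{R+1}+\nu_0\leq\eps^{3R/4},
\]
because $\nu_0=e^{-8R^6}$ and $\log(1/\eps)\leq R$. Finally, $\overline Z$ is small in $H^4\cap W^{4,\infty}$, so we can define $\bV=\Theta^{-1}(\overline Z)$. The spaces $H^3$, $H^4$ and $W^{4,\infty}$ are algebras and $\Theta^{-1}$ is analytic. Hence \eqref{eq:app1} holds, and \eqref{eq:app2} follows from the last two estimates and \eqref{eq:cons}. Theorem \ref{th:app} is proved.\hfill$\square$

\subsection{Lower bound on the lifespan}\label{se:life}

\begin{proof}[Proof of Theorem \ref{th:main}]
As long as $V$ exists and $t\leq T_0$, the difference $\tV=V-\bV$ solves
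\[
\partial_t\tV-\B\tV+\A(\bV+\tV,D)\tV+\A(\tV,D)\bV=-\mathcal E(\bV).
\]
Let $y(t)=\norm{\tV(t)}_{H^3}$. We perform the usual energy estimate for symmetric systems \cite{Ma}, justified by mollification. The operator $\B$ does not contribute. The term $\A(\tV,D)\tV$ contributes at most $Cy^3$. In the two terms which contain $\bV$, we use the Leibniz rule, integrate by parts when four derivatives fall on $\tV$, and put all the derivatives of $\bV$ in $L^\infty$. This gives
\[
\frac{d}{dt}y^2\leq C\big(\norm{\bV}_{W^{4,\infty}}+y\big)y^2+C\eps^{R/2}y,\qquad y(0)\leq\eps\delta_\eps+\eps^{R/2}.
\]
By \eqref{eq:app1} and \eqref{eq:kappa},
\begin{equation}\label{eq:L1}
\int_0^{T_0}\norm{\bV}_{W^{4,\infty}}\,dt\leq\eps N^C\leq1 .
\end{equation}
So, as long as $\int_0^ty\leq1$, Gronwall's lemma gives
\begin{equation}\label{eq:y}
y(t)\leq C_1\big(\eps\delta_\eps+(1+T_0)\eps^{R/2}\big)\leq C_1\eps\big(\delta_\eps+e^{-3R}\big).
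\end{equation}
Take $c=1/(4C_1)$ in \eqref{eq:main}. For $t\leq T_\eps/\eps\leq T_0$, the bound \eqref{eq:y} implies $\int_0^ty\leq\frac14+C_1e^{-2R}\leq\frac12$. By continuity, \eqref{eq:y} holds as long as $V$ exists and $t\leq T_\eps/\eps$. The $H^3$ norm of $V$ thus stays bounded, and $T^\star_\eps>T_\eps$.

We return to the slow time. By \eqref{eq:app1}, \eqref{eq:y} and the inequality $e^{-3R}\leq(1+T_0)^{-1}$,
\[
\norm{U^\eps(t)}_{W^{1,\infty}}=\eps^{-1}\norm{V(t/\eps)}_{W^{1,\infty}}\leq\frac{N^C}{1+t/\eps}+C\delta_\eps .
\]
With \eqref{eq:kappa}, this is the second inequality in \eqref{eq:asymp}. For the first one, Duhamel's formula, Theorem \ref{th:app} and \eqref{eq:L1} give, on $[0,T_0]$,
\[
\norm{\bV(t)-e^{t\B}\bV(0)}_{H^3}\leq C\int_0^{T_0}\norm{\bV}_{H^3}\norm{\bV}_{W^{4,\infty}}\,dt'+T_0\eps^{R/2}\leq\eps^2N^C .
\]
It remains to add $y(t)+y(0)$ and to divide by $\eps$.
\end{proof}

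\subsection{Upper bound on the lifespan}

\begin{proof}[Proof of Proposition \ref{pr:blow}]
Here the constants may depend on $U_0$ and $\lambda$. We use the fast time and the variables $(w,\rho-1)=\Theta(V)$. For small $\eps$ the initial density is positive, and it stays positive along the flow. By finite speed of propagation (see \cite{Si85}; the Coriolis term does not enter the local energy identity), $V(t)$ is supported in a ball $\{|x|\leq R_0+t\}$. Set
\[
X(t)=\int e^{\lambda(x_3-t)}(\rho-1+w_3)\,dx,\qquad I(t)=\int_{|x|\leq R_0+t}e^{\lambda(x_3-t)}\,dx .
\]
By \eqref{eq:pos}, $X(0)\geq c\eps$. The section of the ball at height $x_3$ has area at most $2\pi(R_0+t)(R_0+t-x_3)$, so $I(t)\leq C(1+t)$. The Coriolis force has no vertical component. Hence \eqref{eq:cons} gives
\[
X'(t)=\lambda\int e^{\lambda(x_3-t)}\Big(\frac{w_3^2}{\rho}+\Pi(\rho)\Big)dx .
\]
The function in parentheses is convex in $(\rho,w_3)$. With $p=2\gamma/(\gamma+1)\in(1,2)$, it satisfies
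\[
\frac{w_3^2}{\rho}+\Pi(\rho)\geq c\min\big\{|\rho-1+w_3|^2,\ |\rho-1+w_3|^p\big\}.
\]
For $\rho\leq2$, this follows from $\Pi(\rho)\geq c(\rho-1)^2$. For $\rho\geq2$, it follows from $\Pi(\rho)\geq c\rho^\gamma\geq c\rho^p$ and from Young's inequality $|w_3|^p\leq w_3^2/\rho+\rho^\gamma$. In particular $X$ is nondecreasing, and Jensen's inequality yields
\[
X'\geq cI\min\{(X/I)^2,(X/I)^p\}\geq\frac{c}{1+t}\min\{X^2,X^p\}.
\]
Therefore $c\log(1+t)\leq\int_{c\eps}^\infty\max\{X^{-2},X^{-p}\}\,dX\leq C/\eps$ on the whole interval of existence.
\end{proof}

\appendix

\section{Approximation of semialgebraic functions}

This appendix contains the proof of Proposition \ref{pr:int}. The first lemma is a variant of the monotonicity argument used in Yomdin--Gromov parametrizations (see \cite{Yo}).

\begin{lemma}\label{le:taylor}
Let $I$ be a bounded open interval and $f:I\to[-1,1]$ a smooth function. Suppose that each of $f',\dots,f^{(n+1)}$ has constant sign, possibly zero. Then
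\[
\frac{|f^{(j)}(y)|}{j!}\leq\Big(\frac{2e}{\dist(y,\partial I)}\Big)^j\qquad\text{for }y\in I,\ 1\leq j\leq n .
\]
\end{lemma}

\begin{proof}
The function $|f^{(j)}|$ is monotone, so it is at least $|f^{(j)}(y)|$ on one side of $y$. Let $0<a<\dist(y,\partial I)$, and form on that side the $j$-th finite difference of $f$ with step $a/j$. Its modulus is at most $2^j$. By the mean value theorem it is at least $(a/j)^j|f^{(j)}(y)|$. We conclude with $j^j\leq e^jj!$.
\end{proof}

We define \emph{cells of degree at most $k$} by induction on the dimension. The only cell in $\R^0$ is the point. A cell in $\R^m$ is a set $\{(x,y):x\in\mathcal C,\ a(x)<y<b(x)\}$. Here $\mathcal C\subset\R^{m-1}$ is a cell of degree at most $k$, and $a$, $b$ are polynomials of degree at most $k$ with $a<b$ on $\mathcal C$. Cells are connected.

\begin{lemma}\label{le:cells}
For each $m$ there is $C_m$ with the following property. Let $\ell\geq2$ and $2\leq d\leq e^\ell$. Consider at most $d$ functions $h_i:[0,1]^m\to[-1,1]$ of complexity at most $d$. Then there are at most $(d\ell)^{C_m}$ disjoint cells in $[0,1]^m$, of degree at most $\ell^{C_m}$ and of total measure at least $1-e^{-\ell}$, on each of which every $h_i$ is within $e^{-\ell}$ of a polynomial of degree at most $\ell^{C_m}$.
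\end{lemma}

\begin{proof}
We argue by induction on $m$, the case $m=0$ being trivial. Constants may depend on $m$. We write points as $(x,y)\in[0,1]^{m-1}\times[0,1]$, and we set $n=\lceil4\ell\rceil$ and $\delta=e^{-\ell}/8$.

\medskip\noindent\textit{Step 1. Break points.} Let $\mathcal Q_i$ consist of the polynomials $Q(x,y,z)$ which describe the graph of $h_i$, together with all their derivatives in $z$. The fibre of the graph over $(x,y)$ is a single point. Hence one of the describing polynomials vanishes at $z=h_i(x,y)$ without vanishing identically in $z$. So some $Q\in\mathcal Q_i$ has a simple root there. By implicit differentiation, a continuous simple root $z(y)$ of $Q(x,y,\cdot)$ is smooth, and
\begin{equation}\label{eq:implicit}
z^{(j)}=\frac{Q_j}{(\partial_zQ)^{2j-1}},
\end{equation}
where $Q_j(x,y,z)$ is a polynomial of degree at most $2jd$.

We call $y$ a break point over $x$ in three cases: if $y\in\{0,1\}$; if some $h_i(x,\cdot)$ is discontinuous at $y$; or if, for some $i$ and some $Q\in\mathcal Q_i$, the sign of one of $Q,Q_1,\dots,Q_{n+1}$ along the graph of $h_i(x,\cdot)$ is not constant near $y$. A semialgebraic function of one variable is piecewise continuous and has piecewise constant sign. So there are finitely many break points over each $x$. By Proposition \ref{pr:CAD}, they form a set of complexity at most $(d\ell)^C$. They are then listed in increasing order by at most $(d\ell)^C$ functions of $x$, of complexity at most $(d\ell)^C$.

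Between two consecutive break points, $h_i(x,\cdot)$ is a continuous simple root of one fixed $Q$. By \eqref{eq:implicit}, it satisfies the assumptions of Lemma \ref{le:taylor}.

\medskip\noindent\textit{Step 2. Taylor expansion in $y$.} Divide $[\delta,1-\delta]$ into at most $C\ell$ intervals, each of length at most $1/11$ of its distance to $\{0,1\}$. Transport this subdivision affinely to each interval between consecutive break points. We obtain $K\leq(d\ell)^C$ pairs of functions $a_k\leq b_k$ from $[0,1]^{m-1}$ to $[0,1]$, which we set equal to zero where they are not defined. For each $x$, the intervals $(a_k(x),b_k(x))$ are disjoint and have total length $1-2\delta$. Since $2e/11<1/2$, Lemma \ref{le:taylor} shows that on each of them
\begin{equation}\label{eq:taylor}
\Big|h_i(x,y)-\sum_{j<n}c_{ijk}(x)\,s^j\Big|\leq2^{-n}\leq\delta,\qquad s=\frac{y-a_k(x)}{b_k(x)-a_k(x)},\qquad|c_{ijk}|\leq1 .
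\end{equation}
Here $c_{ijk}=(b_k-a_k)^j\,\partial_y^jh_i(x,a_k)/j!$, and $c_{ijk}=0$ where the interval is empty. By \eqref{eq:implicit} and Proposition \ref{pr:CAD}, the functions $a_k$, $b_k$ and $c_{ijk}$ have complexity at most $(d\ell)^C$.

\medskip\noindent\textit{Step 3. Approximation in $x$.} Let $\beta=\delta/K$. We apply the induction hypothesis to the family of all the functions
\[
a_k,\qquad b_k,\qquad c_{ijk},\qquad g_k=\frac{\beta}{\max\{b_k-a_k,\beta\}},\qquad\one_{\{b_k-a_k\geq\beta\}},
\]
with $d'=(d\ell)^C$ and $\ell'=C'\ell$. As $d\leq e^\ell$, we can choose the constant $C'$ so that $d'\leq e^{\ell'}$ and $\beta':=e^{-\ell'}\leq\beta\delta/(10n^2)$.

Let $\mathcal C$ be one of the resulting cells, and denote the approximating polynomials on $\mathcal C$ by tildes. Each indicator is constant on $\mathcal C$, since it is within $\beta'<1/2$ of a continuous function on a connected set. For each $k$ such that $b_k-a_k\geq\beta$ on $\mathcal C$, we keep the cell
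\[
\big\{(x,y):\ x\in\mathcal C,\ \widetilde a_k(x)+\beta'<y<\widetilde b_k(x)-\beta'\big\}.
\]
It lies in $\{a_k<y<b_k\}$, and its height is at least $b_k-a_k-4\beta'>0$. These cells are disjoint, and there are at most $(d\ell)^C$ of them. They miss a set of measure at most $\beta'+2\delta+K\beta\leq e^{-\ell}$.

On such a cell, the polynomial $\widetilde s=(y-\widetilde a_k)\widetilde g_k/\beta$ satisfies $|\widetilde s-s|\leq3\beta'/\beta\leq\delta/(3n^2)$. Hence $\sum_{j<n}\widetilde c_{ijk}\widetilde s^{\,j}$ is within $\delta$ of the sum in \eqref{eq:taylor}, and so within $e^{-\ell}$ of $h_i$. All the degrees are at most $Cn(\ell')^{C_{m-1}}\leq\ell^{C_m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:int}]
We split $h$ into four nonnegative parts, and we rescale the variables and the values. We may then assume that $h$ maps $[0,1]^{m+m'}$ to $[0,1]$, provided that we obtain an error at most $e^{-\ell'}$ in $L^2([0,1]^m)$, where $\ell'=C\ell$. Let $v(x)=\int h(x,y)\,dy$. We may take $M=\sup v>0$.

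Apply Lemma \ref{le:cells} with $4\ell'$ in place of $\ell$, and add $e^{-4\ell'}$ to the approximating polynomials. We obtain at most $(d\ell)^C$ cells $\mathcal C_j$ and polynomials $P_j$, all of degree at most $\ell^C$, such that $h\leq P_j\leq h+2e^{-4\ell'}$ on $\mathcal C_j$. The functions $v_j=\int P_j\one_{\mathcal C_j}\,dy$ are nonnegative, and
\[
\Big\Vert v-\sum_jv_j\Big\Vert_{L^2}\leq\Big\Vert h-\sum_jP_j\one_{\mathcal C_j}\Big\Vert_{L^2}\leq3e^{-2\ell'}.
\]
Each $v_j$ is obtained from $P_j$ by $m'\leq7$ integrations between polynomial limits. It is therefore a polynomial of degree at most $\ell^C$ on the projection of $\mathcal C_j$, which is a cell, and it vanishes elsewhere. In particular, for $a>0$, the set $\{v_j>a\}$ is bounded and has complexity at most $\ell^C$.

Replacing every $v_j$ by $\min\{v_j,M\}$ does not increase the error at any point. Indeed, where some $v_j$ exceeds $M$, the new sum lies between $M\geq v$ and the old sum. Finally, for any integer $L\geq1$,
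\[
\Big|\min\{v_j,M\}-\sum_{i=1}^L\frac ML\,\one_{\{v_j>iM/L\}}\Big|\leq\frac ML .
\]
For $L$ large, the total error is at most $e^{-\ell'}$. The sum of all the coefficients is $M$ times the number of cells, which is at most $(d\ell)^CM$.
\end{proof}

\end{document}
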